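\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Mst}{\overline{\mathcal{M}}_g}
\newcommand{\Mbar}{\overline{\mathrm{M}}_g}
\newcommand{\Mg}{\mathrm{M}_g}
\newcommand{\Bs}{\mathbf{B}}
\newcommand{\Bp}{\mathbf{B}_+}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

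\title[Stable base loci and slopes of $k$-gonal families]
{Stable base loci on the moduli space of curves and slopes of $k$-gonal families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Proofs of general type for moduli spaces of curves and of differentials
depend on effective divisors of small slope that avoid a prescribed locus.
We show that in large genus, for every slope greater than six, such divisors
avoid any given smooth curve unless it has bounded gonality or its Jacobian
has extra endomorphisms. In particular, the pluricanonical maps of
$\Mbar$ embed $\Mg$ away from a closed subset of dimension at most $2g+31$,
which is optimal up to the additive constant. We also determine the sharp
upper bound for the slope of a family of $k$-gonal curves of large genus
without extra endomorphisms, extending to all~$k$ the bounds of
Cornalba--Harris and Xiao for $k=2$ and of Stankova-Frenkel for $k=3$.
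Both results come from the geometry of the diagonal in the square of the curve.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\Mbar$ be the coarse moduli space of complex stable curves of genus~$g$,
with Hodge class~$\lambda$ and total boundary class~$\delta$. The
\emph{slope} of the divisor class $s\lambda-\delta$ is~$s$, and the slope of
a complete, non-isotrivial, generically smooth one-parameter family of stable
curves is the ratio $\delta/\lambda$ of the two degrees. The canonical class
of the moduli stack has slope $13/2$. Effective divisors of slope $6+O(1/g)$
show that $\Mbar$ is of general type in large genus (\cite{HM82,EH87}; see
\cite{Far26} for the present range). The same divisors enter the proofs that
strata of Abelian differentials are of general type, given by
Chen--Costantini--M\"oller \cite{CCM} and, for the minimal even spin
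components, by Bud--Chen--M\"oller \cite{BCM}. There one has to check, by
degeneration, that the chosen divisor does not contain the stratum.

We address the question behind these checks: which smooth curves lie on
\emph{all} effective divisors of a given slope? That is, we ask for the stable
base locus $\Bs(s\lambda-\delta)$, or for the possibly larger augmented base
locus $\Bp(s\lambda-\delta)$. For $s=13/2$ this amounts to asking which curves
survive in the canonical model of~$\Mbar$, the endpoint of the Hassett--Keel
program (see \cite{HH13}, and the introduction of \cite{DP}).

No smooth curve lies in the base locus if $s>8+4/g$, and the hyperelliptic
curves do if $s<8+4/g$ (\cite{CH88,Xia87,Mor98}). The thresholds are also
understood for the general trigonal curve (\cite{SF00,FJ13,DP}). Near
$s=13/2$, the upper bounds for the base locus that we know of come from
particular divisors, such as the Brill--Noether and Petri divisors, and say
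nothing about the curves contained in them. Our first result confines the base
locus to codimension $g-O(1)$. We write $JC$ for the Jacobian of~$C$.

\begin{theorem}\label{intro:base}
Let $k\geq 3$ and $g\geq k^3$, and let $s\geq 6+\frac{9}{k-1}$ be rational. If
$C$ is a smooth curve of genus~$g$ and gonality at least~$k$ with
$\End(JC)=\bZ$, then $[C]\notin\Bp(s\lambda-\delta)$. Moreover,
\[
\dim\bigl(\Bp(s\lambda-\delta)\cap \Mg\bigr)\;\leq\; 2g+2k-7\,.
\]
\end{theorem}

Since the hyperelliptic locus has dimension $2g-1$, the base locus in $\Mg$
has dimension $2g+O(1)$ for each fixed $6<s\leq 8$. The case $k=19$ concerns
the canonical class.

\begin{cor}\label{intro:canonical}
For $g\geq 19^3$, the birational map from $\Mbar$ to its canonical model is an
open embedding on the complement in $\Mg$ of a closed subset of dimension at
most $2g+31$. Every curve in this subset has gonality at most~$18$ or
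satisfies $\End(JC)\neq\bZ$.
\end{cor}

The dual problem is to bound the slopes of families. Stankova-Frenkel
\cite[Section~1]{SF00}, following Harris, asked whether special linear series
stratify $\Mbar$ by successively smaller slopes, and what the successive
bounds are. The same problem is well known in the theory of fibered surfaces
(see the introductions of \cite{CS,Eno}). The sharp bound is $8+4/g$ for
hyperelliptic families \cite{CH88,Xia87}, it is $36(g+1)/(5g+1)$ for trigonal
families \cite{SF00}, and the bound $6+12/(g+1)$ holds for maximal gonality in
odd genus \cite{HM82,Kon99}. There are partial results for tetragonal families
\cite{BZ}. We obtain the sharp bound for every gonality.

\begin{theorem}\label{intro:slope}
Let $k\geq 2$. Consider a non-isotrivial family of stable curves of genus~$g$
over a smooth projective curve whose very general fiber~$C$ is smooth, and
suppose that one of the following holds:
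\begin{enumerate}
\item[(a)] $g\geq k^2$, and there is a cover $C\to\bP^1$ of degree~$k$ with
doubly transitive monodromy;
\item[(b)] $g\geq 27k^3$, the gonality of~$C$ is at least~$k$, and
$\End(JC)=\bZ$.
\end{enumerate}
Then
\begin{equation}\label{eq:sharp}
\frac{\delta}{\lambda}\;\leq\; s(g,k)\;\coloneqq\;
\frac{12k\,(2g+k-1)}{2(2k-1)g+(k-1)(k-2)}\,.
\end{equation}
In both cases equality is attained whenever $k(k-1)$ divides $2g-2+2k$.
\end{theorem}

The numbers $s(g,2)$ and $s(g,3)$ are the hyperelliptic and trigonal bounds
above, and $s(g,k)$ decreases to $6+6/(2k-1)$ as $g\to\infty$. In the notation
of surface theory, \eqref{eq:sharp} reads
\[
\frac{K_f^2}{\chi_f}\;\geq\;\frac{24(g-1)(k-1)}{2(2k-1)(g-1)+k(k+1)}\,.
\]
Enokizono \cite{Eno} proved this inequality for primitive \emph{cyclic} covers
of ruled surfaces.

Gonality alone does not control base loci or slopes. Double covers of a fixed
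curve of genus~$h$ move in families of slope $12-4(g-1)/(g-h)$ (see
\cite{CS}). For a general curve of genus $h\approx g/10$, these covers have
gonality growing with~$g$, and the slope exceeds~$7$. The number six in
Theorem~\ref{intro:base} cannot be lowered either, because a general pencil of
plane curves of degree~$d$ has slope $6(d-1)/(d-2)$, and its very general
member has gonality $d-1$ and no extra endomorphisms.

\medskip
\paragraph{\textbf{Strategy of proof and its limits}}
We measure a curve~$C$ by the Seshadri constant $\tau(C)$ of $K_{C\times C}$
along the diagonal. In Section~\ref{sec:jets} we restrict pluricanonical forms
on $C\times C$ to a large infinitesimal neighborhood of the diagonal. Over the
moduli space, this exhibits a vector bundle as a quotient of a nef bundle
near~$[C]$. The conormal sheaf of the diagonal is the sheaf of K\"ahler
differentials, which differs from the dualizing sheaf at the nodes, and as a
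result the determinant of the quotient has slope close to six. This gives
Theorem~\ref{thm:tau}, valid for every smooth curve in every genus. In
Section~\ref{sec:corr} we show that $\tau(C)$ is small only if $C$ has a
correspondence of small degree with many fixed points. In
Section~\ref{sec:gonal} we apply the Hodge index theorem to the correspondence
defined by a pencil, which yields the exact constant in~\eqref{eq:sharp}.

The invariant $\tau(C)$ was studied by Hwang--To \cite{HT12}, who related it
to gonality and injectivity radius. It is closely connected with the nef cone
of the symmetric square \cite{Kou93}, and Ross \cite{Ros06} used thickenings
of curves in $C\times C$ to study slope stability. Our restriction maps are
built from the higher Gaussian maps of Wahl \cite{Wah90}. Taking determinants
of quotients of nef bundles is the method of Viehweg and Koll\'ar
\cite{Kol90}, and the Hodge index theorem already appears in the trigonal case
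\cite{SF00}.

We do not claim that the number $18$ in Corollary~\ref{intro:canonical} is
optimal. It cannot be replaced by anything smaller than~$6$, because
$s(g,6)>13/2$. On the other hand $s(g,7)<13/2$ for $g>309$, so $6$ is the
right number for the corresponding question about families. We treat only
semistable fibrations, and we do not decide which curves with extra
endomorphisms actually lie in the base loci. Proposition~\ref{prop:bounded}
gives a necessary condition.

\medskip
\paragraph{\textbf{Strata of differentials}}
A single curve with large $\tau$ in a subvariety of a stratum guarantees that
divisors of slope close to six restrict effectively to that subvariety. For
Teichm\"uller curves this gives a new bound on the sum of Lyapunov exponents.
See Section~\ref{subsec:strata}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The moduli space of stable curves}\label{sec:background}

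This section collects the facts about divisor classes and base loci that we
need. We denote by $\Mst$ the moduli stack, $g\geq 2$, and by
$\pi\colon\cC\to\Mst$ the universal curve, with relative dualizing
sheaf~$\omega$. We identify $\Pic(\Mst)_\bQ$ with $\Pic(\Mbar)_\bQ$.

\medskip
\paragraph{\textbf{Tautological classes}}
Let $\kappa=\pi_*(c_1(\omega)^2)$ and $V_m=\pi_*\omega^m$. By Mumford
\cite{Mum77},
\begin{equation}\label{eq:mumford}
\kappa=12\lambda-\delta\qquad\text{and}\qquad
c_1(V_m)=\lambda+\binom m2\kappa\,.
\end{equation}
The first relation holds for every generically smooth family of connected
nodal curves over a smooth projective curve. Here a node with local equation
$xy=t^\ell$ contributes its \emph{thickness}~$\ell$ to~$\delta$. The class
$s\lambda-\delta$ is ample for $s>11$ \cite{CH88}. The bundles $V_m$ are nef
for $m\geq 2$ \cite{Kol90}, and hence so are their tensor and exterior powers
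\cite[Section~6.2]{Laz04}.

\medskip
\paragraph{\textbf{Base loci}}
The stable base locus $\Bs(L)$ of a $\bQ$-divisor class~$L$ is the
intersection of the supports of all effective $\bQ$-divisors of class~$L$. The
augmented base locus $\Bp(L)$ is the intersection of the sets $\Bs(L-A)$ over
all ample $\bQ$-classes~$A$. It equals $\Bs(L-A)$ for every sufficiently
small~$A$ \cite{ELMNP}. In particular, $|mL|$ embeds the complement of
$\Bp(L)$ when $m$ is sufficiently divisible. A complete curve that is not
contained in $\Bs(L)$ has non-negative degree on~$L$.

\begin{lemma}\label{lem:nefquotient}
Let $W$ be a nef vector bundle and $N$ a line bundle on~$\Mst$. If there is a
morphism $W\to N$ which is non-zero at the point~$x$, then $x\notin\Bs(N+A)$
for every ample $\bQ$-class~$A$.
\end{lemma}

\begin{proof}
Choose a normal projective variety~$Y$ with a map to $\Mst$ such that
$Y\to\Mbar$ is finite and surjective, and pull everything back to~$Y$. The
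$\bQ$-twisted bundle $W\langle A\rangle$ is ample
\cite[Section~6.2]{Laz04}, so $\Sym^pW\otimes\cO(pA)$ is globally generated
for $p$ large and divisible. Hence $p(N+A)$ is generated by global sections at
each of the finitely many points above~$x$, and a general section vanishes at
none of them. The push-forward of its divisor to~$\Mbar$ avoids~$x$, and its
class is a positive multiple of $N+A$.
\end{proof}

\medskip
\paragraph{\textbf{The canonical model}}
Let $g\geq4$. By \cite{HM82} we have $K_{\Mbar}=13\lambda-2\delta-\delta_1$,
and pluricanonical forms on the smooth locus of $\Mbar$ extend to any
resolution. If $\Mbar$ is of general type, its canonical model exists by
\cite{BCHM}, and it is the image of the map given by $|mK_{\Mbar}|$ for
sufficiently divisible~$m$. The term $\delta_1$ is harmless for our purposes.

\begin{lemma}\label{lem:delta1}
We have $\Bp(K_{\Mbar})\cap\Mg\subseteq\Bp(13\lambda-2\delta)$.
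\end{lemma}

\begin{proof}
Write $13\lambda-2\delta=A+E+c\delta_1$, where $A$ is ample, $c\geq0$, and $E$
is an effective divisor that avoids a given point of $\Mg$ and does not contain
the boundary divisor~$\Delta_1$. The divisor $\Delta_1$ is covered by pencils
of elliptic tails, on which $\lambda=1$, $\delta=11$ and $\delta_1=-1$.
Intersecting with a general such pencil gives $c\geq 9$. Therefore
$K_{\Mbar}-A=E+(c-1)\delta_1$ is effective and avoids the given point.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Jets along the diagonal}\label{sec:jets}

We now construct effective divisors that avoid a given curve. Their slope is
governed by the following invariant.

\begin{definition}
For a smooth curve~$C$ of genus $g\geq2$ with diagonal
$\Delta\subset C\times C$, let
\[
\tau(C)=\sup\{\,t\geq 0\;:\;K_{C\times C}-t\Delta\ \text{is nef}\,\}\,.
\]
\end{definition}

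Since $K_{C\times C}$ is ample, $\tau(C)$ is positive and
$K_{C\times C}-t\Delta$ is ample for $0\leq t<\tau(C)$. For $t>0$ we put
\begin{equation}\label{eq:sigma}
\sigma(t)\;=\;\frac{6(t^2+6t+12)}{t^2+3t+6}\;=\;6+\frac{18(t+2)}{t^2+3t+6}
\;<\;6+\frac{18}{t+1}\,.
\end{equation}

\begin{theorem}\label{thm:tau}
Let $C$ be a smooth curve of genus $g\geq2$. Then
$[C]\notin\Bp(s\lambda-\delta)$ for every rational number
$s>\sigma(\tau(C))$.
\end{theorem}

Let $\cU\subset\Mst$ be the open substack of curves with at most one node. Its
complement has codimension two. Until the proof of the theorem we work
over~$\cU$. The total space~$\cC$ is smooth, and the nodes form a smooth
substack of codimension two which maps isomorphically to the boundary divisor
of~$\cU$. Let $\fm$ be its ideal sheaf. In local coordinates in which $\pi$ is
given by $xy=t$ we have $\fm=(x,y)$, and the natural map $\Omega_\pi\to\omega$
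identifies $\Omega_\pi$ with $\fm\otimes\omega$.

\begin{lemma}\label{lem:graded}
Let $j\geq 0$ and $a\geq j+2$. Then $R^1\pi_*(\fm^j\otimes\omega^a)=0$, and
$\pi_*(\fm^j\otimes\omega^a)$ is a vector bundle on~$\cU$ with first Chern
class
\[
\lambda+\binom a2\kappa-\binom{j+1}{2}\delta\,.
\]
\end{lemma}

\begin{proof}
We have $R^1\pi_*\omega^a=0$, so by \eqref{eq:mumford} we may assume
$j\geq 1$. Let $\mathcal{T}=\pi_*(\omega^a\otimes\cO/\fm^j)$. We claim that
$V_a\to\mathcal{T}$ is surjective. By Nakayama's lemma it is enough to check
this at a curve $C_0$ with one node. Let $\nu\colon\wt C_0\to C_0$ be the
normalization and $p,q$ the preimages of the node. The $j$-th power of the
maximal ideal of the node in $C_0$ is $\nu_*\cO(-jp-jq)$, so we need
\[
H^1\bigl(\wt C_0,\ \nu^*\omega_{C_0}^a(-jp-jq)\bigr)=0\,.
\]
Each component of $\wt C_0$ has genus $h\geq 1$ and contains $e\geq1$ of the
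points $p,q$. The degree of the line bundle on it is
$a(2h-2)+(a-j)e>2h-2$. This proves the claim and the vanishing of $R^1\pi_*$.

The sheaf $\mathcal{T}$ is filtered by vector bundles on the boundary divisor,
of ranks $1,2,\ldots,j$, coming from the quotients $\fm^i/\fm^{i+1}$. It
therefore has projective dimension one and first Chern class
$\binom{j+1}2\delta$. Hence the kernel of $V_a\to\mathcal{T}$ is locally free,
and its class follows from~\eqref{eq:mumford}.
\end{proof}

Let $q\colon\cC\times_\cU\cC\to\cU$ be the projection and $\cI$ the ideal
sheaf of the diagonal. For $m\geq2$ and $n\geq 1$ we define
\[
Q_{m,n}=q_*\bigl((\omega^m\boxtimes\omega^m)\otimes\cO/\cI^n\bigr)\,.
\]

\begin{prop}\label{prop:class}
The sheaf $Q_{m,n}$ is a vector bundle on~$\cU$, and
\[
c_1(Q_{m,n})=n\lambda+\Bigl(\binom{2m+n}{3}-\binom{2m}{3}\Bigr)\kappa
-\binom{n+1}{3}\delta\,.
\]
Its fiber at a smooth curve~$C$ is $H^0(n\Delta,\,mK_{C\times C}|_{n\Delta})$.
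\end{prop}

\begin{proof}
We have $\cI/\cI^2=\Omega_\pi=\fm\otimes\omega$. Since $\fm$ is locally
generated by a regular sequence, $\Sym^j\fm=\fm^j$. We obtain a surjection
\[
\fm^j\otimes\omega^j=\Sym^j(\cI/\cI^2)\longrightarrow\cI^j/\cI^{j+1}\,.
\]
It is an isomorphism away from the nodes and its source is torsion-free, so it
is an isomorphism. Thus $(\omega^m\boxtimes\omega^m)\otimes\cO/\cI^n$ is
filtered by the sheaves $\fm^j\otimes\omega^{2m+j}$ on the diagonal, for
$0\leq j<n$. By Lemma~\ref{lem:graded}, $Q_{m,n}$ is filtered by their direct
images, which are vector bundles, and summing over~$j$ gives its class. On a
smooth curve the graded pieces $\omega_C^{2m+j}$ have no higher cohomology, so
the last statement follows from cohomology and base change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tau}]
Choose a rational number $0<t<\tau(C)$ with $\sigma(t)<s$. Let $m$ be large
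and divisible, and put $n=tm$. Since $K_{C\times C}-t\Delta$ is ample, Serre
vanishing gives $H^1(C\times C,\,mK_{C\times C}-n\Delta)=0$. Therefore the
restriction map
\[
V_m\otimes V_m=q_*(\omega^m\boxtimes\omega^m)\longrightarrow Q_{m,n}
\]
is surjective at~$[C]$. If $r$ is the rank of $Q_{m,n}$, we obtain a morphism
\begin{equation}\label{eq:det}
\textstyle\bigwedge^r(V_m\otimes V_m)\longrightarrow\det Q_{m,n}
\end{equation}
on~$\cU$ which is non-zero at~$[C]$. The stack $\Mst$ is smooth and the
complement of~$\cU$ has codimension two. Hence $\det Q_{m,n}$ extends to a
line bundle~$N$ on $\Mst$, and \eqref{eq:det} extends to a morphism from a nef
bundle to~$N$.

By Proposition~\ref{prop:class} and \eqref{eq:mumford}, the class of~$N$ is a
combination of $\lambda$ and~$\delta$, and
\[
\lim_{m\to\infty}\frac{6}{m^3}\,c_1(N)
=\bigl((t+2)^3-8\bigr)\kappa-t^3\delta
=2t(t^2+3t+6)\,\bigl(\sigma(t)\lambda-\delta\bigr)\,.
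\]
For large~$m$, the class of~$N$ is thus a positive multiple of
$s'\lambda-\delta$ with $s'<s$. For a small rational number $\eta>0$ write
\[
s\lambda-\delta=(1-\eta)(s'\lambda-\delta)+2A\,,\qquad
2A=\bigl(s-(1-\eta)s'\bigr)\lambda-\eta\delta\,.
\]
The slope of~$A$ tends to infinity as $\eta\to0$, so $A$ is ample. By
Lemma~\ref{lem:nefquotient}, the point $[C]$ does not lie in
$\Bs(s\lambda-\delta-A)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Correspondences and the Seshadri constant of the diagonal}
\label{sec:corr}

To use Theorem~\ref{thm:tau} we need lower bounds for~$\tau(C)$. We first show
that only curves of bounded degree in $C\times C$ can make $\tau(C)$ small.
We then bound $\tau(C)$ in terms of the gonality when $\End(JC)=\bZ$, and
finally estimate the dimension of the locus where this condition fails.

\subsection{Correspondences with many fixed points}

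Let $\Gamma\subset C\times C$ be an irreducible curve different from~$\Delta$.
Let $a=\Gamma\cdot(C\times\{y\})$ and $b=\Gamma\cdot(\{x\}\times C)$, and call
$r=a+b$ the \emph{degree} of~$\Gamma$. Then
\begin{equation}\label{eq:test}
(K_{C\times C}-t\Delta)\cdot\Gamma=(2g-2)r-t\,\Gamma\cdot\Delta\,.
\end{equation}
As $(K_{C\times C}-t\Delta)\cdot\Delta>0$ for $t\geq0$, these curves
determine~$\tau(C)$. The normalization of~$\Gamma$ covers~$C$ with degree
$\max(a,b)\geq r/2$. By adjunction and Riemann--Hurwitz we get
$\Gamma^2+(2g-2)r\geq(g-1)r$, that is,
\begin{equation}\label{eq:adjunction}
2ab-\Gamma^2\;\leq\;\frac{r^2}{2}+(g-1)r\,.
\end{equation}

\begin{prop}\label{prop:bounded}
If $\tau(C)<T$ and $g\geq(T+2)^2$, then there is an irreducible curve
$\Gamma\neq\Delta$ in $C\times C$ of degree $r<T^2$ with
$\Gamma\cdot\Delta>(2g-2)r/T$.
\end{prop}

\begin{proof}
By \eqref{eq:test} there is a curve $\Gamma$ with
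$\Gamma\cdot\Delta>(2g-2)r/T$. Project $\Gamma$ and $\Delta$ to the orthogonal
complement of the two fiber classes, on which the intersection form is
negative definite. The projections have squares $\Gamma^2-2ab$ and $-2g$, and
their product is $\Gamma\cdot\Delta-r$. The Cauchy--Schwarz inequality and
\eqref{eq:adjunction} give
\[
\frac{r^2(2g-2-T)^2}{2g\,T^2}\;<\;\frac{(\Gamma\cdot\Delta-r)^2}{2g}
\;\leq\;\frac{r^2}{2}+(g-1)r\,.
\]
Since $(2g-2-T)^2/(2g)-T^2/2\geq 2g-2(T+2)-T^2/2\geq g-1$, we obtain $r<T^2$.
\end{proof}

For example, if $g\geq 37^2$, every smooth curve in $\Bp(13\lambda-2\delta)$
has $\tau<35$ by Theorem~\ref{thm:tau} and~\eqref{eq:sigma}. It thus carries a
correspondence of degree less than $35^2$ with more than $(2g-2)/35$ fixed
points, counted with multiplicity.

\subsection{Curves without extra endomorphisms}

Suppose that $\End(JC)=\bZ$. Then $\Pic(C\times C)$ is generated by $\Delta$
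and the pullbacks from the two factors. For every curve~$\Gamma$ there is
therefore a unique integer~$\nu$, its \emph{valence}, such that
$\cO(\Gamma+\nu\Delta)=A\boxtimes A'$ for line bundles $A$ and $A'$ on~$C$.
Their degrees are $a+\nu$ and $b+\nu$, which gives
\begin{equation}\label{eq:valence}
\Gamma\cdot\Delta=r+2g\nu\qquad\text{and}\qquad \Gamma^2=2ab-2g\nu^2\,.
\end{equation}

\begin{lemma}\label{lem:valence}
Let $k\geq2$ and $g\geq k^3$. Suppose that $\End(JC)=\bZ$ and that $C$ has
gonality at least~$k$. Then every irreducible curve $\Gamma\neq\Delta$
satisfies $r\geq 2(k-1)\nu$.
\end{lemma}

\begin{proof}
Assume that $r<2(k-1)\nu$, so that $\nu\geq1$ and $\Gamma$ is not a fiber. By
\eqref{eq:adjunction} and \eqref{eq:valence} we have
$2g\nu^2<2(k-1)^2\nu^2+2g(k-1)\nu$, hence
\begin{equation}\label{eq:nuupper}
\nu\,\bigl(g-(k-1)^2\bigr)<g(k-1)\,.
\end{equation}

By symmetry let $a\leq b$, so that $e\coloneqq\deg A=a+\nu<k\nu$. Let $\theta$
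be a section of $A\boxtimes A'$ with divisor $\Gamma+\nu\Delta$, and let
$V\subseteq H^0(C,A)$ be the span of the sections $\theta(\cdot,y)$ for
$y\in C$. The divisor of~$\theta$ contains no fiber, so $V$ has no base points
and defines a non-degenerate map $\phi\colon C\to\bP^N$. At a general
point~$y$ the vanishing sequence of~$V$ is $(0,1,\ldots,N)$, and
$\theta(\cdot,y)$ vanishes at~$y$ to order exactly~$\nu$. Hence $N\geq\nu$.

As $JC$ is simple, either the image of~$\phi$ is a rational curve, or $\phi$
is birational onto its image. In the first case $\phi$ has degree at least~$k$
and its image has degree at least~$N$, which contradicts $e<k\nu$. In the
second case $N\geq2$, so that $2(N-1)\geq\nu$, and Castelnuovo's bound
\cite[Chapter~III]{ACGH} gives
\[
g\;\leq\;\frac{(e-1)^2}{2(N-1)}\;<\;k^2\nu\,.
\]
Together with \eqref{eq:nuupper} this yields $g-(k-1)^2<k^2(k-1)$, which is
impossible for $g\geq k^3$.
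\end{proof}

\begin{prop}\label{prop:gonality}
Under the hypotheses of Lemma~\ref{lem:valence},
\[
\tau(C)\;\geq\;\frac{2(k-1)(g-1)}{g+k-1}\;\geq\;2k-3\,.
\]
Moreover, every cover $C\to\bP^1$ of degree~$k$ has doubly transitive
monodromy.
\end{prop}

\begin{proof}
By \eqref{eq:valence} and Lemma~\ref{lem:valence} we have
$\Gamma\cdot\Delta\leq r\,(g+k-1)/(k-1)$ for every irreducible
$\Gamma\neq\Delta$. The first inequality now follows from \eqref{eq:test}, and
the second from $2k(k-1)\leq g$.

Given a cover of degree~$k$, the curve residual to~$\Delta$ in
$C\times_{\bP^1}C$ has valence one and degree $2(k-1)$. One of its components
has positive valence, and by Lemma~\ref{lem:valence} this component has degree
at least $2(k-1)$. The residual curve is therefore irreducible, which means
that the monodromy is doubly transitive.
\end{proof}

\subsection{The locus of extra endomorphisms}

The next statement is due to Ciliberto, van der Geer and Teixidor i Bigas
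\cite{CGT92}. We include a proof for completeness.

\begin{prop}\label{prop:CGT}
If $Z\subseteq\Mg$ is irreducible of dimension at least $2g-1$, then
$\End(JC)=\bZ$ for very general $[C]\in Z$.
\end{prop}

\begin{proof}
Otherwise, by Baire's theorem, there is a smooth open piece of the preimage
of~$Z$ in Teichm\"uller space on which a flat non-scalar endomorphism
$\epsilon$ of $H^1(C,\bQ)$ preserves the Hodge structure. Let $\epsilon'$ be
its adjoint for the intersection form, and let $E=H^0(C,\omega_C)$ at a point
of this piece. The codifferential of the period map is the multiplication
$\Sym^2E\to H^0(\omega_C^2)$. Consequently the conormal space of~$Z$ contains
\[
\epsilon(\alpha)\,\beta-\alpha\,\epsilon'(\beta)\qquad
\text{for all }\alpha,\beta\in E\,.
\]
Passing to $\epsilon\pm\epsilon'$, and then to the square if necessary, we may
assume that either $\epsilon'=\epsilon$ is not a scalar, or
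$\epsilon'=-\epsilon\neq0$ and $\epsilon^2$ is a scalar.

In the first case $\epsilon$ is self-adjoint for the Hodge metric and has at
least two eigenvalues on~$E$. If $E_1$ is one eigenspace and $E_2$ is the sum
of the others, the conormal space contains $E_1\cdot E_2$. In the second case
$\epsilon$ is skew-adjoint and has an eigenspace $E_1\subseteq E$ of dimension
at least $g/2$ with non-zero eigenvalue. The conormal space then contains
$E_1\cdot E_1$. The product of non-zero spaces of sections of dimensions $d_1$
and $d_2$ has dimension at least $d_1+d_2-1$. In both cases the codimension
of~$Z$ is thus at least $g-1$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Families of $k$-gonal curves}\label{sec:gonal}

In this section we prove case (a) of Theorem~\ref{intro:slope} and construct
the extremal families. We write $\lambda,\kappa,\delta$ for the degrees of
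these classes on the base~$B$ of the family. By \eqref{eq:mumford}, inequality
\eqref{eq:sharp} is equivalent to
\begin{equation}\label{eq:rho}
\delta\leq\rho\,\kappa\,,\qquad\text{where}\quad
\rho=\rho(g,k)\coloneqq\frac{k}{k-1}\Bigl(1+\frac{k+1}{2g-2}\Bigr)\,.
\end{equation}
We first prove an inequality of this form for two auxiliary intersection
numbers, and then compare these numbers with $\delta$ and $\kappa$ at each
singular fiber. No assumption is made on the ramification of the cover or on
the singular fibers.

\subsection{Admissible models}\label{subsec:admissible}

A very general fiber is isomorphic, as an abstract scheme, to the geometric
generic fiber, so the latter has a cover of~$\bP^1$ as in (a). A finite base
change does not affect \eqref{eq:rho}. By properness of the stack of
admissible Galois covers \cite{ACV03}, we may therefore assume the following.
The branch points define a stable pointed curve $(P,p_1,\ldots,p_N)$ of genus
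zero over~$B$, the Galois closure of the cover extends to an admissible
$G$-cover of~$P$, and all points above the~$p_i$ are sections.

Dividing by the stabilizer in~$G$ of one sheet, and of an ordered pair of
distinct sheets, we obtain admissible covers
\[
\phi\colon X\to P\qquad\text{and}\qquad X^{(2)}\to P
\]
of degrees $k$ and $k(k-1)$, together with two projections
$q_1,q_2\colon X^{(2)}\to X$ of degree $k-1$. The stable model of $X\to B$ is
the given family. By double transitivity, the irreducible surface $X^{(2)}$
parameterizes all ordered pairs of distinct points in the unramified fibers
of~$\phi$. Both covers are \'etale away from the nodes of the fibers of~$P$
and the sections~$p_i$. Above a node $xy=t^\ell$ they have the local form
$uv=t^{\ell/m}$, $x=u^m$, $y=v^m$. All three surfaces have only singularities
of type~$A$, so intersection numbers of Weil divisors are defined. Pulling
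back to the Galois closure and summing over pairs of sheets, we find for every
$\bQ$-divisor $A$ on~$X$ that
\begin{equation}\label{eq:pairs}
q_1^*A\cdot q_2^*A=(\phi_*A)^2-A^2\,.
\end{equation}

\medskip
\paragraph{\textbf{Horizontal divisors}}
Let $R=\sum_z(e_z-1)z$ be the ramification divisor of~$\phi$, where $z$ runs
over the sections of~$X$ above the~$p_i$ and $e_z$ is the ramification index.
Write $\phi_*R=\sum_iw_ip_i$. The degree of~$R$ on a fiber is
\[
b=2g-2+2k\,.
\]
Near $(z,z)$, the fiber product $X\times_PX$ has the equation
$u^{e_z}=v^{e_z}$. Its branches other than the diagonal give $e_z-1$ sections
of $X^{(2)}$ which are mapped to~$z$ by both projections and have ramification
index $e_z$ over~$P$. Let $D$ be the sum of all these sections, so that
$q_{1*}D=q_{2*}D=R$. A section with ramification index~$e$ above~$p_i$ has
self-intersection $p_i^2/e$, and distinct sections are disjoint. Since
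$(e-1)^2/e+(e-1)/e=e-1$, we obtain
\begin{equation}\label{eq:horizontal}
R^2+D^2=\sum_iw_i\,p_i^2\,.
\end{equation}

\medskip
\paragraph{\textbf{Vertical divisors}}
In each singular fiber of~$P$ choose a component, the root. For a node~$x$ of
that fiber, of thickness~$\ell_x$, let $T_x$ be the subcurve cut off by~$x$
that does not contain the root. We take as the root a centroid of the dual
tree weighted by $\phi_*R$, which means that
\begin{equation}\label{eq:centroid}
\phi_*R\cdot T_x\leq b/2\qquad\text{for all nodes }x\,.
\end{equation}

A \emph{tail} is a connected component~$Y$ of $\phi^{-1}(T_x)$ for some
node~$x$. To a tail we attach the following numbers: the thickness
$\ell_Y=\ell_x$, the degree $n_Y$ of $Y$ over~$T_x$, the intersection number
$j_Y=R\cdot Y$, the arithmetic genus $h_Y$, the number $c_Y$ of points of~$Y$
above~$x$, and the sum $s_Y=\sum 1/m$ over the local degrees~$m$ at these
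points. The local degrees add up to~$n_Y$. We have
\begin{equation}\label{eq:hurwitz}
\omega_{X/B}=\phi^*\omega_{P/B}+R\,,
\end{equation}
and $\omega_{P/B}\cdot T_x=-1$. Taking degrees on~$Y$ and using
\eqref{eq:centroid}, we get
\begin{equation}\label{eq:dY}
d_Y\coloneqq j_Y-n_Y=2h_Y-2+c_Y\;\leq\; g-1+k-n_Y\,.
\end{equation}
We also put $Y^{(2)}=q_1^{-1}(Y)\cap q_2^{-1}(Y)$. This is a union of
connected components of the preimage of~$T_x$ in $X^{(2)}$, of degree
$n_Y(n_Y-1)$ over~$T_x$. It satisfies $D\cdot Y^{(2)}=j_Y$ and
$q_{i*}Y^{(2)}=(n_Y-1)Y$.

\begin{lemma}\label{lem:orthogonal}
The curves $T_x$ on~$P$ are pairwise orthogonal, and so are the curves $Y$
on~$X$ and the curves $Y^{(2)}$ on $X^{(2)}$. Moreover,
\[
T_x^2=-\frac1{\ell_x}\,,\qquad Y^2=-\frac{n_Y}{\ell_Y}\,,\qquad
(Y^{(2)})^2=-\frac{n_Y(n_Y-1)}{\ell_Y}\,.
\]
\end{lemma}

\begin{proof}
The curve $T_x$ meets the rest of its fiber only at~$x$, with multiplicity
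$1/\ell_x$. Its pullbacks to $X$ and $X^{(2)}$ are reduced, so the
self-intersections follow from the projection formula. Distinct curves of the
same type attached to the same node are disjoint. For nodes $x\neq x'$, either
$T_x$ and $T_{x'}$ are disjoint, or after exchanging them $T_{x'}$ is contained
in $T_x\setminus\{x\}$. In the second case, near each connected component of a
curve attached to~$x'$, a curve attached to~$x$ is either empty or equal to the
whole fiber. Their intersection number is therefore zero.
\end{proof}

\subsection{The index inequality}

We correct $R$ and $D$ by vertical divisors, setting
\[
\wt R=R+\sum_Y\frac{\ell_Yj_Y}{n_Y}\,Y\,,\qquad
\wt D=D+\sum_{Y:\,n_Y\geq2}\frac{\ell_Yj_Y}{n_Y(n_Y-1)}\,Y^{(2)}\,.
\]
Note that $j_Y=0$ if $n_Y=1$. We have $q_{i*}\wt D=\wt R$, and
Lemma~\ref{lem:orthogonal} gives $\wt R\cdot Y=0$ for all tails, as well as
\begin{equation}\label{eq:corrected}
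\wt R^2+\wt D^2=R^2+D^2+\sum_{Y:\,n_Y\geq2}\frac{\ell_Yj_Y^2}{n_Y-1}\,.
\end{equation}

Let $F$ be the class of a fiber of~$P$, and define a class~$H$ by
\begin{equation}\label{eq:H}
\omega_{P/B}=-2H+\sum_x\ell_xT_x\,.
\end{equation}
Then $H\cdot F=1$ and $H\cdot T_x=0$. By \eqref{eq:mumford} in genus zero we
have $\omega_{P/B}^2=-\sum_x\ell_x$, which gives $H^2=0$. The classes $H$, $F$
and $T_x$ span the numerical classes on~$P$, and $\phi_*\wt R$ is orthogonal
to every~$T_x$. Hence
\begin{equation}\label{eq:branch}
\phi_*\wt R\equiv bH+uF\quad\text{and}\quad(\phi_*\wt R)^2=2bu\,,
\qquad\text{where } u=\phi_*R\cdot H\,.
\end{equation}
The auxiliary numbers are
\[
\kappa^*=\wt R^2-4u\qquad\text{and}\qquad\delta^*=\wt R^2+\wt D^2-2u\,.
\]

\begin{prop}\label{prop:index}
If $g\geq k^2$, then $\delta^*\leq\rho\,\kappa^*$.
\end{prop}

\begin{proof}
Let $\vartheta=(k^2-1)/(2g-2)$. Since $\vartheta\leq1/2$, there are real
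numbers $\alpha,\beta$ with $\alpha+\beta=1$ and $2\alpha\beta=\vartheta$. The
divisor
\[
\Xi=\alpha\,q_1^*\wt R+\beta\,q_2^*\wt R-(k-1)\wt D
\]
has degree zero on the fibers of $X^{(2)}\to B$. By the Hodge index theorem,
$\Xi^2\leq0$. Using \eqref{eq:pairs}, \eqref{eq:branch} and
$q_{i*}\wt D=\wt R$, we compute
\begin{align*}
\Xi^2&=(1-\vartheta)(k-1)\wt R^2+\vartheta\,(2bu-\wt R^2)
       -2(k-1)\wt R^2+(k-1)^2\wt D^2\\
     &=(k-1)^2\delta^*-k(k-1+\vartheta)\wt R^2
       +\bigl(2(k-1)^2+2b\vartheta\bigr)u\,.
\end{align*}
As $(b-2k)\vartheta=k^2-1$, the coefficient of~$u$ equals
$4k(k-1+\vartheta)$. Moreover $k(k-1+\vartheta)=(k-1)^2\rho$. Thus
$\Xi^2=(k-1)^2(\delta^*-\rho\,\kappa^*)$.
\end{proof}

\subsection{Contributions of the singular fibers}

We call a tail \emph{contractible} if $h_Y=0$ and $c_Y=1$. For such a tail
$d_Y=-1$ and $s_Y=1/n_Y$. All other tails have $d_Y\geq0$ and $n_Y\geq2$. We
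write $\sum'$ for a sum over the tails that are not contractible.

\begin{lemma}\label{lem:compare}
We have
\[
\delta^*={\sum_Y}'\,\ell_Y\frac{(n_Y+d_Y)(d_Y+1)}{n_Y-1}\,,\qquad
\kappa\geq\kappa^*-{\sum_Y}'\,\ell_Y\frac{d_Y^2}{n_Y}\,,\qquad
\delta\leq{\sum_Y}'\,\ell_Ys_Y\,.
\]
\end{lemma}

\begin{proof}
By adjunction $p_i^2=-\omega_{P/B}\cdot p_i$, so \eqref{eq:H} gives
$\sum_iw_ip_i^2=2u-\sum_Y\ell_Yj_Y$. Combining this with
\eqref{eq:horizontal} and \eqref{eq:corrected}, we find
\[
\delta^*=\sum_{Y:\,n_Y\geq2}\ell_Y\,\frac{j_Y(j_Y-n_Y+1)}{n_Y-1}\,.
\]
Contractible tails contribute zero, and the first formula follows.

By \eqref{eq:hurwitz} and \eqref{eq:H} we have
$\omega_{X/B}=\wt R-2\phi^*H-\sum_Y(\ell_Yd_Y/n_Y)\,Y$. The tails are
orthogonal to $\wt R$ and to $\phi^*H$, so
\[
\omega_{X/B}^2=\kappa^*-\sum_Y\ell_Y\frac{d_Y^2}{n_Y}\,.
\]
Each node of a fiber of~$X$ lies above a unique node~$x$ and on a unique tail
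attached to~$x$. The total thickness of the nodes of $X\to B$ is therefore
$\delta_X=\sum_Y\ell_Ys_Y$. Passing to the stable model preserves~$\lambda$,
and it decreases the total thickness by the sum~$\varepsilon$ of the
thicknesses of those nodes that cut off a subcurve of arithmetic genus zero.
By \eqref{eq:mumford},
\[
\delta=\delta_X-\varepsilon\qquad\text{and}\qquad
\kappa=\omega_{X/B}^2+\varepsilon\,.
\]
Each contractible tail contributes to~$\varepsilon$ its own attaching node, of
thickness $\ell_Y/n_Y=\ell_Ys_Y=\ell_Yd_Y^2/n_Y$. This gives the two
inequalities.
\end{proof}

It remains to verify an elementary inequality for each tail.

\begin{lemma}\label{lem:local}
Let $g\geq k^2$, $2\leq n\leq k$ and $0\leq d\leq d_0\coloneqq g-1+k-n$ be
integers. Let $m_1,\ldots,m_c$ be positive integers with sum~$n$, where
$c\leq d+2$, and put $s=\sum_i1/m_i$. Then
\[
\Phi\coloneqq\frac{(n+d)(d+1)}{n-1}-\rho\,\frac{d^2}{n}-s\;\geq\;0\,.
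\]
\end{lemma}

\begin{proof}
Write $n\Phi=n\Psi-\gamma d^2$, where
\[
\Psi=d+1-s+\frac{2d+1}{n-1}\,,\qquad
\gamma=\rho-\frac n{n-1}=\rho'-\frac{k-n}{(k-1)(n-1)}\,,
\]
and $\rho'=\frac{k(k+1)}{(k-1)(2g-2)}$. From $k\leq2(k-1)$ and $g\geq k^2$ we
get
\begin{equation}\label{eq:rhoprime}
(g-1)\rho'\leq k+1\qquad\text{and}\qquad\gamma\leq\rho'\leq\frac1{k-1}\,.
\end{equation}

Suppose first that $d\leq n-1$. If $c\leq d+1$, then $s\leq d+1$. If $c=d+2$,
then by convexity $s$ is largest when all but one of the $m_i$ are equal to
one, and so
\[
s\;\leq\; d+1+\frac1{n-d-1}\;\leq\; d+1+\frac{d+1}{n-1}\,.
\]
In both cases $\Psi\geq d/(n-1)$. Since $\gamma d\leq1$ by
\eqref{eq:rhoprime}, we obtain $n\Phi\geq d-\gamma d^2\geq0$.

Now suppose that $n-1\leq d\leq d_0$. Using $s\leq n$ we have
\[
n\Phi\;\geq\;G(d)\coloneqq(n+2)d-n(n-1)-\gamma d^2\,.
\]
This is non-negative if $\gamma\leq0$. If $\gamma>0$, then $G$ is concave and
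it suffices to check the two endpoints. By \eqref{eq:rhoprime},
$G(n-1)=(n-1)(2-\gamma(n-1))\geq0$. Since $d_0\geq k^2-1\geq n(n-1)$, we have
$G(d_0)\geq d_0(n+1-\gamma d_0)$. Finally, again by \eqref{eq:rhoprime},
\begin{align*}
\gamma d_0&=(g-1)\rho'+(k-n)\Bigl(\rho'-\frac{d_0}{(k-1)(n-1)}\Bigr)\\
&\leq k+1+(k-n)\Bigl(\frac1{k-1}-\frac{k+1}{k-1}\Bigr)\;\leq\; n+1\,.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:casea}
Inequality \eqref{eq:sharp} holds under hypothesis {\rm(a)} of
Theorem~\ref{intro:slope}.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:index} and Lemma~\ref{lem:compare},
\[
\rho\,\kappa-\delta\;\geq\;{\sum_Y}'\,\ell_Y
\Bigl(\frac{(n_Y+d_Y)(d_Y+1)}{n_Y-1}-\rho\,\frac{d_Y^2}{n_Y}-s_Y\Bigr)\,.
\]
By \eqref{eq:dY}, Lemma~\ref{lem:local} applies to every summand.
\end{proof}

\subsection{Extremal families}

\begin{prop}\label{prop:extremal}
Let $k\geq2$ and $g\geq k^2$, and suppose that $2g-2+2k=k(k-1)e$ for an
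integer~$e$. Then there is a family of stable curves of genus~$g$ over~$\bP^1$
of slope $s(g,k)$ whose very general fiber~$C$ is smooth, has gonality~$k$,
satisfies $\End(JC)=\bZ$, and is a cover of~$\bP^1$ of degree~$k$ with
monodromy group~$S_k$.
\end{prop}

\begin{proof}
The assumption $g\geq k^2$ implies $e\geq3$. In the total space~$T$ of
$\cO_{\bP^1}(e)$ consider the curves
\begin{equation}\label{eq:spectral}
y^k+a_1y^{k-1}+\cdots+a_k=0\,,\qquad
(a_i)\in\bA\coloneqq\bigoplus_{i=1}^kH^0(\bP^1,\cO(ie))\,.
\end{equation}
They have arithmetic genus~$g$. Any two components of such a curve have
intersection number at least~$e$. Hence the members with at most one node and
no other singularity are irreducible, and therefore stable. The general member
is smooth and simply branched, so its monodromy group is~$S_k$. A pencil of
degree less than~$k$ would then give a birational model in
$\bP^1\times\bP^1$ and force $g\leq(k-1)(k-2)$. Thus the gonality is~$k$.

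A singularity at a given point of~$T$ imposes three independent affine
conditions on~$\bA$. Hence the singular members form an irreducible
hypersurface~$\Sigma$. A degenerate Hessian is a further non-trivial
condition, and singularities at two given points, if possible at all, impose
six independent conditions. The members that are neither smooth nor one-nodal
thus form a subset~$\Sigma'$ of codimension at least two. It is invariant under
rescaling~$y$.

Now let $B=\bP^1$ and take general $a_i\in H^0(\bP^1\times B,\cO(ie,i))$ in
\eqref{eq:spectral}. This is a general section of a globally generated vector
bundle on~$B$ with fiber~$\bA$. It therefore avoids~$\Sigma'$, and we may
choose it to pass through a very general point of~$\bA$. We obtain a family
$f\colon S\to B$ of stable curves. The surface~$S$ is finite of degree~$k$ over
$\bP^1\times B$, the sheaf $\omega_f$ is the pullback of
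$\cO((k-1)e-2,\,k-1)$, and
$f_*\omega_f=\bigoplus_{i=1}^{k-1}H^0(\cO(ie-2))\otimes\cO_B(i)$. Consequently
\[
\kappa=2k(k-1)\bigl((k-1)e-2\bigr)\,,\qquad
\lambda=\sum_{i=1}^{k-1}i(ie-1)=\frac{k(k-1)\bigl((2k-1)e-3\bigr)}{6}\,,
\]
and $\delta/\kappa=(ke-1)/((k-1)e-2)=\rho(g,k)$.

It remains to show that $\End(JC)=\bZ$ for a very general member of~$\bA$. The
universal curve over~$\bA$ is an affine bundle over~$T$, so it is a rational
variety. By the global invariant cycle theorem, the monodromy on $H^1(C,\bQ)$
has no invariants. As $\Sigma$ is irreducible, the monodromy group is generated
by Picard--Lefschetz transvections whose vanishing cycles form a single orbit
up to sign. These cycles span $H^1(C,\bQ)$, since their orthogonal complement
is invariant. An endomorphism~$\epsilon$ of the very general Jacobian commutes
with a subgroup of finite index, and so with a positive power of each
transvection. Hence it commutes with $v\mapsto\langle v,w\rangle w$ for every
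vanishing cycle~$w$. It follows that each~$w$ is an eigenvector of~$\epsilon$,
and that the eigenspaces of~$\epsilon$ are monodromy invariant. One eigenspace
then contains all vanishing cycles, so $\epsilon$ is a scalar.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounding base loci and slopes}\label{sec:final}

We now assemble the results stated in the introduction and record their
consequences for strata.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{intro:base}]
By Proposition~\ref{prop:gonality} we have $\tau(C)+1\geq2(k-1)$. Hence
\eqref{eq:sigma} gives
\[
\sigma(\tau(C))<6+\frac9{k-1}\leq s\,,
\]
and the first statement follows from Theorem~\ref{thm:tau}.

Let $Z$ be an irreducible component of $\Bp(s\lambda-\delta)\cap\Mg$. If
$\dim Z\leq2g-2$, there is nothing to prove. Otherwise a very general member
of~$Z$ has no extra endomorphisms by Proposition~\ref{prop:CGT}, and so it has
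gonality at most $k-1$. The curves of gonality at most $k-1$ form a closed
subset of $\Mg$ of dimension at most $2g+2(k-1)-5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:canonical}]
Apply Theorem~\ref{intro:base} with $k=19$ and $s=13/2$. By
Lemma~\ref{lem:delta1}, the closed subset $\Bp(K_{\Mbar})\cap\Mg$ has dimension
at most $2g+31$ and consists of curves of the two stated types. On its
complement, $|mK_{\Mbar}|$ is an embedding for sufficiently divisible~$m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:slope}]
Case (a) is Proposition~\ref{prop:casea}. In case (b), let $k'\geq k$ be the
gonality of~$C$. If $k'\geq3k$, we apply Theorem~\ref{intro:base} with $3k$ in
place of~$k$. The family is not contained in the base locus, and so
\[
\frac\delta\lambda\;\leq\;6+\frac9{3k-1}\;<\;6+\frac6{2k-1}\;<\;s(g,k)\,.
\]
If $k'<3k$, then $g\geq k'^3$. By Proposition~\ref{prop:gonality}, a cover
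$C\to\bP^1$ of degree~$k'$ has doubly transitive monodromy, and case (a) gives
$\delta\leq\rho(g,k')\,\kappa$. For $2\leq i<3k$ we have
\[
\rho(g,i)-\rho(g,i+1)\;\geq\;\frac1{i(i-1)}-\frac1{2g-2}\;>\;0\,.
\]
Hence $\rho(g,k')\leq\rho(g,k)$, which proves \eqref{eq:sharp}. The statement
about equality is Proposition~\ref{prop:extremal}.
\end{proof}

\subsection{Subvarieties of strata}\label{subsec:strata}

Theorem~\ref{thm:tau} applies to curves with extra endomorphisms as well,
provided $\tau$ can be bounded. Besides Proposition~\ref{prop:bounded}, one
may use the theorem of Hwang--To \cite{HT12} that
$\tau(C)\geq4\sinh^2(\varrho/4)$, where $\varrho$ is the injectivity radius of
the hyperbolic metric on~$C$. For instance, no curve with $\varrho\geq8$ lies
in $\Bp(K_{\Mbar})$.

Let $\mu=(m_1,\ldots,m_n)$ be a partition of $2g-2$, let
$\bP\Omega\mathcal{M}_{g,n}(\mu)$ be the projectivized stratum of Abelian
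differentials of type~$\mu$, and put $\kappa_\mu=\sum_im_i(m_i+2)/(m_i+1)$.

\begin{cor}\label{cor:strata}
Let $Z\subseteq\bP\Omega\mathcal{M}_{g,n}(\mu)$ be an irreducible subvariety,
and let $\tau=\tau(C)$ for the underlying curve~$C$ of any one point of~$Z$.
\begin{enumerate}
\item[(i)] For every rational $s>\sigma(\tau)$ there is an effective
$\bQ$-divisor of class $s\lambda-\delta$ on~$\Mbar$ whose support does not
contain the image of~$Z$.
\item[(ii)] If $Z$ is a Teichm\"uller curve, then the sum~$L$ of its
non-negative Lyapunov exponents satisfies
\[
L\;\leq\;\frac{\kappa_\mu}{6}\Bigl(1+\frac3\tau+\frac6{\tau^2}\Bigr)\,.
\]
\end{enumerate}
\end{cor}

\begin{proof}
Statement (i) is immediate from Theorem~\ref{thm:tau}. It implies that the
closure of a Teichm\"uller curve has slope at most $\sigma(\tau)$. This slope
equals $12-\kappa_\mu/L$ by \cite{CM12}. Since
$12-\sigma(\tau)=6\tau^2/(\tau^2+3\tau+6)$, statement (ii) follows.
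\end{proof}

For the minimal strata $\kappa_\mu<2g$. A Teichm\"uller curve in a minimal
stratum that contains one surface of large injectivity radius therefore has
$L\leq(1/3+\varepsilon)g$, whereas the general bound of Yu--Zuo \cite{YZ13} is
$L\leq(g+1)/2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
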